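\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bs}{\backslash}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\mL}{\mathfrak{m}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\spL}{\mathfrak{sp}}
\newcommand{\fL}{\mathfrak{f}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
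\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rnk}{\operatorname{rk}}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}

\begin{document}

\title[Rigidity of actions of rank one lattices]{On the global topological
rigidity of actions of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study actions by homeomorphisms of lattices in $\SO(n,1)$, $\SU(n,1)$,
$\Sp(n,1)$ and $F_4^{-20}$ on tori and nilmanifolds. Under an explicit
condition on the highest weights of the linear data, every such action is
semiconjugate to an affine action. No invariant measure, hyperbolic element
or lift to the universal cover is required. The proof rests on a sharp
vanishing theorem for cohomology with coefficients in arbitrary Banach spaces.
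\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simple Lie group with finite center whose Lie algebra
$\gL$ is one of
\[
\so(n,1),\ n\ge3;\qquad \su(n,1),\ n\ge 2;\qquad \spL(n,1),\ n\ge2;\qquad
\fL_4^{-20}.
\]
These are the simple Lie algebras of real rank one other than $\so(2,1)$. Let
$\Gamma\subset G$ be a lattice. If $\gL=\so(3,1)$, we assume that $\Gamma$ is
cocompact. Let $Y=U/\Delta$ be a compact nilmanifold, for instance a torus,
and let $U=U_1\supset\dots\supset U_{r+1}=\{1\}$ be the lower central series
of the simply connected nilpotent group $U$. An action $\alpha$ of $\Gamma$ on
$Y$ by homeomorphisms induces an outer action on $\Delta=\pi_1(Y)$, and hence
a representation $\rho$ on the vector space $\bigoplus_j U_j/U_{j+1}$. We call
$\rho$ the linear data of $\alpha$. The problem of global topological rigidity
asks whether $\alpha$ is semiconjugate to an action by affine maps.

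For a single homeomorphism with hyperbolic linear data this is a theorem of
Franks \cite{Fr}. For free groups it fails, even in the presence of Anosov
elements, see \cite[section 1.1]{BRW}. Margulis and Qian \cite{MQ} obtained a
semiconjugacy for lattices with property (T), assuming a form of hyperbolicity,
an invariant measure of full support and a lift of the action to $U$. See also
Fisher and Whyte \cite{FW} and the survey \cite[section 7]{Fi}. For lattices of
higher rank, Brown, Rodriguez Hertz and Wang \cite[Theorem 1.3]{BRW} removed
the invariant measure, provided that the action lifts and some $\rho(\gamma)$
is hyperbolic. Their proof uses that the restricted weights of $\rho$ are not
positively proportional to roots. This has no counterpart in rank one, where
all weights and roots lie on one line. Moreover, lattices in $\SO(n,1)$ and
$\SU(n,1)$ do not have property (T), and many of them map onto non-abelian free
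groups.

We show that global topological rigidity nevertheless holds in rank one, as
soon as the highest weights of $\rho$ avoid an explicit set. Let $V$ be an
irreducible finite-dimensional complex representation of $G$ with highest
weight $\Lambda$. For classical $\gL$ write $\Lambda=k_1e_1+k_2e_2+\cdots$ in
the standard coordinates. We call $V$ \emph{ample} if
\begin{equation}\label{ample}
\begin{array}{ll}
|k_2|>1 & \text{for } \gL=\so(n,1),\\[2pt]
k_1-k_n\ge 2\ \text{ and }\ k_2-k_{n+1}\ge2\qquad & \text{for }\gL=\su(n,1),\\[2pt]
\Lambda\ne 0,\ e_1,\ e_1+e_2 & \text{for }\gL=\spL(n,1),\\[2pt]
\dim V\neq 1,\ 26 & \text{for }\gL=\fL_4^{-20}.
\end{array}
\end{equation}
A finite-dimensional real representation of $\Gamma$ is called ample if its
complexification is a direct sum of representations $V_i\otimes\sigma_i$, where
$V_i$ is ample and $\sigma_i$ is a unitary representation of $\Gamma$. Our main
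result reads as follows.

\begin{thrm}\label{Thrm1}
Let $\alpha$ be an action of $\Gamma$ by homeomorphisms on a compact
nilmanifold $Y=U/\Delta$ with ample linear data. Then there exist an action
$\alpha_0$ of $\Gamma$ on $Y$ by affine maps and a continuous surjection
$h\colon Y\to Y$, homotopic to the identity, such that
\[
h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h,\qquad\gamma\in\Gamma.
\]
The map $h$ is unique up to left translation by an element of $U$. If some
$\alpha(\gamma)$ is an Anosov diffeomorphism, then $h$ is a homeomorphism.
\end{thrm}

For $\Sp(n,1)$ and $F_4^{-20}$, every finite-dimensional representation of
$\Gamma$ is a sum of representations of $G$ tensored with unitary ones. This is
superrigidity, see \cite{Co} and \cite[section 3]{FH}. So for these groups
Theorem \ref{Thrm1} applies to all actions whose linear data do not involve one
of three, respectively two, representations of $G$. An example without
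hyperbolic elements is the adjoint representation of a non-uniform lattice.
The theorem also applies to $\SO(n,1;\Z)\cap \SO^0(n,1)$, $n\ge4$, acting on
integral Weyl tensors, where $\Lambda=2e_1+2e_2$. Anosov actions arise from
arithmetic subgroups of $\Spin(n,1)$ and half-integral $\Lambda$.

On tori the affine models are described by torsion in the cohomology of
$\Gamma$.

\begin{cor}\label{Cor}
Let $\rho\colon\Gamma\to\GL_d(\Z)$ be ample. Up to conjugation by translations,
the affine actions on $\T^d$ with linear data $\rho$ correspond bijectively to
the elements of the finite group $H^2(\Gamma,\Z^d)_{\mathrm{tors}}$. Every
action by homeomorphisms with linear data $\rho$ is semiconjugate, by a map
homotopic to the identity, to exactly one of them. On a subgroup of finite
index it is semiconjugate to $\rho$.
\end{cor}

The number of models can be large. For cocompact arithmetic subgroups of
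$\SO^0(3,1)$ defined by quadratic forms over totally real Galois fields,
M\"uller and Pfaff \cite[Theorem 1.1 and section 3]{MP} constructed integral
modules $M_m$ whose constituents have highest weights $me_1\pm me_2$. These are
ample for $m\ge 2$, and their theorem gives
$\log|H^2(\Gamma,M_m)|\ge c\,m\rnk_\Z M_m$ for some $c>0$ and all large $m$.

Our second result concerns translations on homogeneous spaces. Let $L$ be a
connected Lie group, let $\Delta\subset L$ be a cocompact lattice, and equip
$L/\Delta$ with a Riemannian metric. Fix a finite generating set $S$ of
$\Gamma$.

\begin{thrm}\label{Thrm2}
Let $\pi\colon\Gamma\to L$ be a homomorphism such that $\Ad\circ\pi$ is ample.
There exist $\varepsilon_0,C>0$ with the following property. Let
$\varepsilon\le\varepsilon_0$ and let $\alpha$ be an action of $\Gamma$ on
$L/\Delta$ by homeomorphisms with $\dist(\alpha(s)y,\pi(s)y)\le\varepsilon$ for
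all $s\in S$ and all $y$. Then there is a continuous surjection
$h\colon L/\Delta\to L/\Delta$ such that
\[
h(\alpha(\gamma)y)=\pi(\gamma)h(y),\qquad \dist(h(y),y)\le C\varepsilon
\]
for all $\gamma\in\Gamma$ and $y\in L/\Delta$.
\end{thrm}

In particular, for $G=\Sp(n,1)$ or $F_4^{-20}$ the action of any lattice on a
compact quotient $G/\Delta$ is topologically stable.

Both theorems are deduced from the following vanishing theorem.

\begin{thrm}\label{Thrm3}
For an irreducible finite-dimensional complex representation $V$ of $G$ the
following are equivalent.
\begin{enumerate}
\item $V$ is ample.
\item $H^0(\Gamma,B\otimes V)=H^1(\Gamma,B\otimes V)=0$ for every isometric
representation of $\Gamma$ on a complex Banach space $B$.
\item $H^1(\Gamma,\ell^\infty(\Gamma)\otimes V)=0$.
\end{enumerate}
\end{thrm}

For cocompact $\Gamma$ and $B=\C$ the vanishing is due to Raghunathan
\cite{Ra}, for a larger class of $V$. Hilbert spaces $B$ were treated by Zimmer
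\cite{Zi} and by Fisher and Hitchman \cite{FH}. These proofs use Bochner
formulas. To dispense with invariant measures we need spaces of continuous
functions, for which no such formula is available. By Theorem \ref{Thrm3},
condition \eqref{ample} cannot be improved for the vanishing theorem. We do not
know whether it is necessary in Theorems \ref{Thrm1} and \ref{Thrm2}, and we do
not address the differentiability of $h$.

Here is the idea of the proof. A cocycle determines a Lipschitz section of the
flat bundle with fibre $B\otimes V$ over the symmetric space of $G$. The
component of this section of highest restricted weight $\mu$ has a boundary
value. The boundary values of flat sections are characterized by finitely many
homogeneous differential equations, those of the first operator in the
Bernstein--Gelfand--Gelfand complex \cite{Le}. By a scaling argument, the
boundary value of any Lipschitz section satisfies those equations whose order is
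less than $\mu$. Condition \eqref{ample} is exactly this inequality. For the
adjoint representation the resulting statement is a linear analogue of Pansu's
theorem \cite{Pa} on quasi-isometries of quaternionic and Cayley hyperbolic
spaces. An extension operator, similar in spirit to the visual extension of
vector fields \cite[Appendix B]{Mc}, takes care of the cusps and of the
converse.

Section \ref{prelim} contains the algebraic input. Theorem \ref{Thrm3} is
proved in section \ref{seccoh}, Theorem \ref{Thrm1} and Corollary \ref{Cor} in
section \ref{secnil}, and Theorem \ref{Thrm2} in section \ref{sechom}.

\section{Preliminaries}\label{prelim}

Let $G=NAK$ be an Iwasawa decomposition, let $M$ be the centralizer of $A$ in
$K$, and put $P=MAN$. Let $H\in\aL$ be the element whose eigenvalues on $\nL$
are $1$ and possibly $2$. Put $a_t=\exp(tH)$ and $\delta_t(n)=a_tna_{-t}$.
Elements of $\gL$ and of the complexified enveloping algebra $\cU(\nL)$ act on
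functions as left-invariant differential operators. We grade $\cU(\nL)$ by the
eigenvalues of $H$.

Choose a Cartan subalgebra of $\mL\oplus\aL$ and a system of positive roots of
$\gL_\C$ containing the roots of $\nL_\C$. Let $\Sigma$ be the set of simple
roots $\beta$ with $\beta(H)\ne0$. They satisfy $\beta(H)=1$. Let $V$ be an
irreducible representation with highest weight $\Lambda$, and put
\[
\mu=\Lambda(H),\qquad d_\beta=\langle\Lambda,\beta^\vee\rangle+1.
\]
For $\fL_4^{-20}$ write $\Lambda=\sum b_i\omega_i$, with the simple roots
$\beta_i$ and fundamental weights $\omega_i$ numbered as in Bourbaki. Then one
has
\[
\begin{array}{l|l|l|l}
\gL & H & \Sigma & \mu-d_\beta\\ \hline
\so(3,1) & (1,0) & e_1-e_2,\ e_1+e_2 & k_2-1,\ -k_2-1\\
\so(n,1),\ n\ge4 & (1,0,\dots,0) & e_1-e_2 & k_2-1\\
\su(n,1) & (1,0,\dots,0,-1) & e_1-e_2,\ e_n-e_{n+1} &
k_2-k_{n+1}-1,\ k_1-k_n-1\\
\spL(n,1) & (1,1,0,\dots,0) & e_2-e_3 & k_1+k_3-1\\
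\fL_4^{-20} & \beta_i(H)=\delta_{i4} & \beta_4 & 2b_1+4b_2+3b_3+b_4-1
\end{array}
\]
Thus for $\gL\ne\so(3,1)$ the representation $V$ is ample if and only if
$d_\beta<\mu$ for all $\beta\in\Sigma$. For $\gL=\so(3,1)$ it is ample if and
only if $d_\beta<\mu$ for one $\beta\in\Sigma$, and then $d_{\beta'}>\mu$ for
the other root $\beta'$.

From now on let $V$ be non-trivial, so that $\mu>0$. Let $V^+$ be the
$\mu$-eigenspace of $H$. It is fixed pointwise by $N$. Let $p\colon V\to V^+$
be the projection along the other eigenspaces, and regard $E=(V^+)^*$ as a
subspace of $V^*$ by means of $p$. For $\beta\in\Sigma$ let
$\nL_\beta\subset\nL_\C$ be the $\mL$-submodule generated by a root vector
$X_\beta$.

\begin{lem}\label{Lemrel}
The natural map $\cU(\nL)\otimes E\to V^*$ is onto. Its kernel is generated
over $\cU(\nL)$ by a finite set $\cR$ such that each $R\in\cR$ lies in
$(\nL_\beta)^{d_\beta}\otimes E$ for some $\beta\in\Sigma$. In particular, $R$
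is homogeneous of degree $d_R=d_\beta$.
\end{lem}

\begin{proof}
The space $E$ is an irreducible $(\mL\oplus\aL)$-module which contains a lowest
weight vector $e_0$ of $V^*$, and $\cU(\nL)\otimes E$ is the generalized Verma
module induced from $E$. By \cite[Theorem 21.4]{Hu}, $V^*$ is the quotient of
the Verma module of lowest weight $-\Lambda$ by the submodule generated by the
vectors $X_\beta^{d_\beta}e_0$, where $\beta$ runs through all simple roots.
These vectors are annihilated by the negative root vectors. For
$\beta\notin\Sigma$ they vanish already in $E$. By the Poincar\'e--Birkhoff--Witt
theorem, the kernel is therefore generated over $\cU(\nL)$ by the spaces
$\cU(\mL)(X_\beta^{d_\beta}\otimes e_0)\subset(\nL_\beta)^{d_\beta}\otimes E$,
$\beta\in\Sigma$.
\end{proof}

Let $B$ be a complex Banach space. Put $W=B\otimes V$ and $W^+=B\otimes V^+$.
We fix a basis $(v_i)$ of $V$ and give $W$ the norm
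$|\sum b_i\otimes v_i|=\max|b_i|$. The group $G$ and the projection $p$ act on
$W$ through $V$. For $w\in W$ define
\[
F_w(g)=p(g^{-1}w),\qquad g\in G.
\]
Let $\cD=C_c^\infty(N)\otimes E$. A continuous function $F\colon N\to W^+$ is
paired with $\cD$ by
\[
\langle\varphi\otimes e,F\rangle=\int_N\varphi(n)\,e(F(n))\,dn\in B.
\]
We say that $\psi\in\cD$ is \emph{null} if $\langle\psi,F_v\rangle=0$ for all
$v\in V$. For $R=\sum D_j\otimes e_j\in\cU(\nL)\otimes E$ put
\[
RF=\sum D_j(e_j\circ F),\qquad R^t\varphi=\sum D_j^t\varphi\otimes e_j,
\]
where $D^t$ is the formal transpose and $RF$ is taken in the sense of
distributions. Statements about $B$-valued distributions are always reduced to
scalar ones by applying continuous linear forms on $B$.

For $v\in V$, $e\in E$ and $D\in\cU(\nL)$ one has $D(e\circ F_v)(n)=(nDe)(v)$.
Hence by Lemma \ref{Lemrel} the map $v\mapsto F_v|_N$ is injective, and
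$R^t\varphi$ is null for $R\in\cR$. Choose $\psi_i\in\cD$ with
$\langle\psi_i,F_{v_j}\rangle=\delta_{ij}$ and put
$\Pi(F)=\sum\langle\psi_i,F\rangle\otimes v_i$. Then
\begin{equation}\label{Pi}
\Pi(F_w)=w,\qquad w\in W.
\end{equation}
The group $M$ acts on functions by $(m\cdot F)(n)=mF(m^{-1}nm)$, and
$m\cdot F_w=F_{mw}$. After averaging over $M$ we may therefore assume that
$\Pi(m\cdot F)=m\Pi(F)$.

\begin{lem}\label{Lemnull}
Every null element of $\cD$ has the form $\sum_{R\in\cR}R^t\varphi_R$ with
$\varphi_R\in C_c^\infty(N)$. If $F\colon N\to W^+$ is continuous and $RF=0$
for all $R\in\cR$, then $F=F_w|_N$ for some $w\in W$.
\end{lem}

\begin{proof}
Let $\cD_0$ be the space of all such sums. Make $C_c^\infty(N)$ a right
$\cU(\nL)$-module by $\varphi\cdot D=D^t\varphi$. By Lemma \ref{Lemrel},
\[
\cD/\cD_0\cong C_c^\infty(N)\otimes_{\cU(\nL)}V^*.
\]
The right hand side is the quotient of $C_c^\infty(N)\otimes V^*$ by the
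elements $X\varphi\otimes e+\varphi\otimes Xe$, $X\in\nL$. Sending
$\varphi\otimes e$ to the function $n\mapsto\varphi(n)\,ne$ identifies it with
the quotient of $C_c^\infty(N,V^*)$ by the span of all derivatives $X\Phi$. The
left-invariant vector fields are divergence free and span the tangent bundle.
By de Rham's theorem for compact supports in top degree, the span consists of
the functions with integral zero. So $\cD_0$ has codimension $\dim V$. It is
contained in the space of null elements, which has the same codimension. This
proves the first statement.

If $RF=0$ for all $R\in\cR$, then $F$ is annihilated by all null elements. For
every $\psi\in\cD$ the element $\psi-\sum\langle\psi,F_{v_i}\rangle\psi_i$ is
null. Hence $\langle\psi,F\rangle=\langle\psi,F_{\Pi(F)}\rangle$ for all $\psi$.
\end{proof}

Next let $f\colon P\to W^+$ be continuous with $f(ga_t)=e^{-\mu t}f(g)$. The
functions $F_w$ have this property. For $g\in P$ define $f^g\colon N\to W^+$ by
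$f^g(n)=f(gn)$. Then $f^{n_0a_t}(n)=e^{-\mu t}f(n_0\delta_t(n))$, and therefore
\begin{equation}\label{scaling}
\langle R^t\varphi,f^{n_0a_t}\rangle
=e^{(d_R-\mu)t}\int_N\varphi(n)\,(Rf)(n_0\delta_t(n))\,dn,\qquad R\in\cR.
\end{equation}
Here $Rf$ stands for $R(f|_N)$. As a function of $n_0$, the integral is the
convolution of the distribution $Rf$ with a test function. If
$\int\varphi=1$, it converges to $Rf$ in the sense of distributions as
$t\to-\infty$.

We also need the reduction theory of Garland and Raghunathan \cite{GR}. If
$\Gamma$ is not cocompact, there is a $\Gamma$-invariant locally finite family
of disjoint closed horoballs in $G/K$, consisting of finitely many orbits, whose
complement is relatively compact modulo $\Gamma$. For each of them one can
choose $A$ and $N$ such that it equals $\{na_tK\colon n\in N,\ t\ge t_0\}$. Its
stabilizer $\Gamma_P=\Gamma\cap P$ is then a cocompact subgroup of $NM$. In
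particular, $\Gamma$ is always finitely presented.

\section{Cohomology with Banach coefficients}\label{seccoh}

We keep the notation of section \ref{prelim}. A smooth map $u\colon G\to W$ is
called a \emph{Lipschitz section} if $g^{-1}(Xu)(g)$ is bounded on $G$ for every
$X\in\gL$. We say that $u$ is \emph{bounded} on a subset of $G$ if
$g^{-1}u(g)$ is bounded there. Constant maps are Lipschitz sections. If $u$ is
a Lipschitz section and $\Omega\subset G$ is compact, integration along paths
gives
\begin{equation}\label{lip}
g^{-1}\bigl(u(gx)-u(g)\bigr)=O(1),\qquad g\in G,\ x\in\Omega.
\end{equation}
Furthermore,
\[
\frac{d}{dt}\,p\bigl(g^{-1}u(ga_t)\bigr)
=e^{\mu t}p\bigl((ga_t)^{-1}(Hu)(ga_t)\bigr)=O(e^{\mu t}).
\]
So the boundary value
\[
\partial u(g)=\lim_{t\to-\infty}p\bigl(g^{-1}u(ga_t)\bigr)
\]
exists uniformly in $g$ and differs from $p(g^{-1}u(g))$ by $O(1)$. It is
continuous, it satisfies $\partial u(ga_t)=e^{-\mu t}\partial u(g)$, and
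$\partial w=F_w$ for constant $w$. Together with \eqref{lip} we get
\begin{equation}\label{approx}
(\partial u)^g(n)=F_{g^{-1}u(g)}(n)+O(1),
\end{equation}
uniformly for $g\in P$ and $n$ in a compact subset of $N$.

\begin{lem}\label{Lembdd}
If a Lipschitz section $u$ is bounded on $\Gamma$, then $\partial u=0$ on $N$.
In particular, a constant which is bounded on $\Gamma$ is zero.
\end{lem}

\begin{proof}
The geodesic rays $na_tK$, $t\to-\infty$, have distinct endpoints for distinct
$n$. For all but countably many $n$ the endpoint is not the center of one of the
horoballs. Then there are $t_j\to-\infty$ such that the points $na_{t_j}$ stay
in a compact set modulo $\Gamma$. By \eqref{lip}, $u$ is bounded on these
points. Hence $p(n^{-1}u(na_{t_j}))=O(e^{\mu t_j})$ and $\partial u(n)=0$. The
first claim follows by continuity, and the second from \eqref{Pi}.
\end{proof}

The next proposition is the main step.

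\begin{prop}\label{Propmain}
Let $V$ be ample. For every Lipschitz section $u$ there is a unique $w\in W$
such that $u-w$ is bounded on $G$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{Lembdd}. Put $f=\partial u$ and let
$R\in\cR$, $\varphi\in C_c^\infty(N)$. Since $R^t\varphi$ is null,
\eqref{approx} shows that $\langle R^t\varphi,f^g\rangle$ is bounded for
$g\in P$. By \eqref{scaling},
\begin{equation}\label{decay}
\int_N\varphi(n)\,(Rf)(n_0\delta_t(n))\,dn=O\bigl(e^{(\mu-d_R)t}\bigr),
\end{equation}
uniformly in $n_0\in N$ and $t\in\R$. If $d_R<\mu$, we let $t\to-\infty$ and
obtain $Rf=0$. For $\gL\ne\so(3,1)$ this covers all $R\in\cR$.

For $\gL=\so(3,1)$ we have $N=\C$ and $\dim E=1$. After replacing $z$ by
$\bar z$ if necessary, $\cR=\{\partial_{\bar z}^{\,d},\partial_z^{\,d'}\}$ with
$d<\mu<d'$. We know that $\partial_{\bar z}^{\,d}f=0$. Thus
$f_1=\partial_z^{\,d'}f$ is annihilated by the $d$-th power of the Laplacian.
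So it is smooth, and its mean over the circle of radius $s$ about $z_0$ is a
polynomial in $s^2$ of degree less than $d$. Choose a radial $\varphi$ with
$\int\varphi=1$ and $\int\varphi\,|z|^{2j}=0$ for $0<j<d$. For
$R=\partial_z^{\,d'}$ the left hand side of \eqref{decay} then equals
$f_1(z_0)$ for all $t$. Letting $t\to+\infty$ gives $f_1=0$.

In all cases Lemma \ref{Lemnull} yields $w\in W$ with $f=F_w$ on $N$, and hence
on $NA$. We apply $\Pi$ to \eqref{approx} for the section $u-w$, whose boundary
value vanishes on $NA$. By \eqref{Pi} it follows that $u-w$ is bounded on $NA$.
By \eqref{lip} it is bounded on $G=NAK$.
\end{proof}

We now go in the opposite direction, from boundary values to sections. Let
$f\colon P\to W^+$ be smooth with
\begin{equation}\label{homog}
f(gma_t)=e^{-\mu t}m^{-1}f(g),\qquad g\in P,\ m\in M,\ t\in\R.
\end{equation}
Define
\[
(\cE f)(g)=g\,\Pi(f^g),\qquad g\in P.
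\]
Since $f^{gm}=m^{-1}\cdot f^g$, this function is right $M$-invariant. As
$P/M=G/K$, it extends to a smooth right $K$-invariant function on $G$. By
\eqref{Pi} we have $\cE F_w=w$.

\begin{lem}\label{Lemext}
For every $X\in\gL$ there is $C>0$ such that for all $f$ as above and all
$g=na_tk\in NAK$
\begin{equation}\label{extest}
\bigl|g^{-1}(X\cE f)(g)\bigr|\le C\sum_{R\in\cR}e^{(d_R-\mu)t}\sup_N|Rf|.
\end{equation}
Moreover, $p(n^{-1}(\cE f)(na_t))\to f(n)$ as $t\to-\infty$.
\end{lem}

\begin{proof}
By right $K$-invariance it suffices to treat $k=1$ and $X\in\aL\oplus\nL$. For
$x=n_1a_s$ we have $g^{-1}(\cE f)(gx)=x\,\Pi(f^{gx})$ and
$f^{gx}(n')=e^{-\mu s}f^g(n_1\delta_s(n'))$. Change variables in the integrals
which define $\Pi$, and differentiate at $x=1$. This gives
$\psi_{X,i}\in\cD$, independent of $B$, $f$ and $g$, with
\[
g^{-1}(X\cE f)(g)=\sum_i\langle\psi_{X,i},f^g\rangle\otimes v_i.
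\]
The left hand side vanishes for $f=F_v$, so each $\psi_{X,i}$ is null. Now
\eqref{extest} follows from Lemma \ref{Lemnull} and \eqref{scaling}.

Furthermore, $p(n^{-1}(\cE f)(na_t))$ is obtained by applying $p\circ\Pi$ to the
function $n'\mapsto f(n\delta_t(n'))$. As $t\to-\infty$, this function tends
locally uniformly to the constant $f(n)\in W^+$, which equals $F_{f(n)}|_N$. The
second claim follows from \eqref{Pi}.
\end{proof}

Let $\sigma$ be an isometric representation of $\Gamma$ on $B$. It acts on $W$
by isometries which commute with $G$. A cocycle $c\in Z^1(\Gamma,B\otimes V)$
defines an affine action
\[
\gamma*w=\sigma(\gamma)\gamma w+c(\gamma),
\]
and $c$ is a coboundary if and only if this action has a fixed point. We call
$u\colon G\to W$ equivariant if $u(\gamma g)=\gamma*u(g)$. For smooth
equivariant $u$, the function $|g^{-1}(Xu)(g)|$ is $\Gamma$-invariant.

\begin{prop}\label{Propequiv}
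If $V$ is ample, there exists an equivariant Lipschitz section.
\end{prop}

\begin{proof}
Choose a smooth function $\chi$ on $G/K$ whose $\Gamma$-translates form a
locally finite partition of unity. Then
$u_0(g)=\sum_\gamma\chi(\gamma^{-1}g)c(\gamma)$ is smooth, equivariant and right
$K$-invariant. If $\Gamma$ is cocompact, $u_0$ is a Lipschitz section.

Otherwise $\gL\ne\so(3,1)$, so that $d_R<\mu$ for all $R\in\cR$. Consider one of
the horoballs $\{t\ge t_0\}$, with stabilizer $\Gamma_P$. Put
$f(ga_t)=e^{-\mu t}p(g^{-1}u_0(g))$ for $g\in NM$. Then $f$ satisfies
\eqref{homog}, and
\[
f(\gamma g)=\sigma(\gamma)f(g)+F_{c(\gamma)}(\gamma g),\qquad
\gamma\in\Gamma_P,\ g\in P.
\]
It follows that $\cE f$ is equivariant under $\Gamma_P$. Since $R\in\cR$
annihilates the functions $F_w|_N$, it also follows that the continuous function
$g\mapsto|(Rf^g)(1)|$ on $NM$ is $\Gamma_P$-invariant. Hence $Rf$ is bounded on
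$N$. By \eqref{extest}, $g^{-1}(X\cE f)(g)$ is bounded over the horoball.

Let $\eta$ be a smooth function which vanishes near $(-\infty,t_0]$ and equals
$1$ on $[t_0+1,\infty)$. Over the horoball we replace $u_0$ by
$(1-\eta(t))u_0+\eta(t)\cE f$, which is again $\Gamma_P$-equivariant. We do this
for one horoball in each orbit and extend by equivariance. The resulting smooth
equivariant map satisfies the Lipschitz bound over the smaller horoballs
$\{t\ge t_0+1\}$ and their translates. It does so on the complement too, since
the complement is relatively compact modulo $\Gamma$.
\end{proof}

\begin{prop}\label{Propconv}
Let $V$ be non-trivial and not ample. Then there is a Lipschitz section
$u\colon G\to V$ such that $\partial u|_N\neq F_v|_N$ for all $v\in V$.
\end{prop}

\begin{proof}
We first choose a non-constant smooth function $\phi$ on $N$ which is bounded
together with all its left-invariant derivatives, and which is annihilated by
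$\nL_\beta$ whenever $\beta\in\Sigma$ and $d_\beta<\mu$. If there is no such
$\beta$, any non-zero $\phi\in C_c^\infty(N)$ will do. Otherwise the table shows
that $\gL=\su(n,1)$ and that there is exactly one such $\beta$. Then $N$ is the
Heisenberg group. In the usual coordinates $(z,s)\in\C^{n-1}\times\R$, the space
$\nL_\beta$ is spanned by the fields $\partial_{\bar z_j}-iz_j\partial_s$ or by
their complex conjugates. We take $\phi=\exp(is-|z|^2)$ or its complex
conjugate.

Fix $0\ne v_0\in V^+$ and let $f$ be the function satisfying \eqref{homog} with
$f|_N=\phi\,v_0$. All $Rf$ are bounded, and by Lemma \ref{Lemrel} we have
$Rf=0$ if $d_R<\mu$. By \eqref{extest}, $\cE f$ satisfies the Lipschitz bound for
$t\le1$. Since $\phi$ is bounded, $\cE f$ is bounded on the set $0\le t\le 1$.
Let $\eta$ be smooth, equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. As $t$ is
a Busemann function, its derivatives $Xt$ are bounded. Hence $u=\eta(t)\cE f$
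is a Lipschitz section. By Lemma \ref{Lemext}, $\partial u|_N=\phi\,v_0$. This
function is bounded and non-constant, whereas $F_v|_N$ is a polynomial.
\end{proof}

With these preparations we prove Theorem \ref{Thrm3}. Assume that $V$ is ample.
If $w\in B\otimes V$ is invariant, then $|\gamma^{-1}w|=|\sigma(\gamma)w|=|w|$
for all $\gamma\in\Gamma$, so $w=0$ by Lemma \ref{Lembdd}. Given a cocycle $c$,
choose $u$ by Proposition \ref{Propequiv} and $w$ by Proposition
\ref{Propmain}. For $\gamma\in\Gamma$ and $g\in G$ we have
\[
(\gamma g)^{-1}\bigl(u(\gamma g)-\gamma*w\bigr)
=\sigma(\gamma)\,g^{-1}\bigl(u(g)-w\bigr).
\]
So $u-\gamma*w$ is bounded on $G$, and uniqueness gives $\gamma*w=w$. Thus (1)
implies (2). Clearly (2) implies (3).

Now assume that $V$ is not ample. Let $\Gamma$ act on all functions
$b\colon\Gamma\to V$ by $(\gamma b)(x)=\gamma\,b(x\gamma)$. The bounded functions
form the module $\ell^\infty(\Gamma)\otimes V$, and the invariant functions are
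those of the form $x\mapsto x^{-1}v$. If $V$ is trivial, let $b$ be the word
length. Otherwise let $b(x)=x^{-1}u(x)$, with $u$ as in Proposition
\ref{Propconv}. In both cases $c(\gamma)=\gamma b-b$ is a cocycle with values in
$\ell^\infty(\Gamma)\otimes V$, in the second case by \eqref{lip}. If it were a
coboundary, $b(x)-x^{-1}v$ would be bounded for some $v\in V$. For the word
length this is false. In the second case Lemma \ref{Lembdd} would give
$\partial u=F_v$ on $N$, contrary to the choice of $u$. So (3) fails, and
Theorem \ref{Thrm3} is proved. \qed

In the applications we use the theorem in the following real form. If $\rho$ is
an ample representation on a real vector space $Z$, and $\Gamma$ acts
isometrically on a real Banach space $B$, then
\begin{equation}\label{real}
H^0(\Gamma,B\otimes Z)=H^1(\Gamma,B\otimes Z)=0.
\end{equation}
Indeed, the complexification of $B\otimes Z$ is a finite sum of modules
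$(B_\C\otimes\sigma_i)\otimes V_i$, and $\Gamma$ acts isometrically on
$B_\C\otimes\sigma_i$ with the injective tensor norm.

\section{Actions on nilmanifolds}\label{secnil}

Let $Y=U/\Delta$ and let $\alpha$ be an action of $\Gamma$ on $Y$ by
homeomorphisms. As in \cite{FW} and \cite{BRW}, we argue by induction along a
central series. Working modulo translations makes a lifting hypothesis
unnecessary.

For $0\le j\le r$ let $\cF_j$ be the set of continuous maps
$f\colon U\to U/U_{j+1}$ with $f(x\lambda)=f(x)\lambda$ for all
$\lambda\in\Delta$. These are the maps $f(x)=q(x\Delta)\,x$, where
$q\colon Y\to U/U_{j+1}$ is continuous. Let $\cM_j$ be the quotient of $\cF_j$ by
left multiplication with constants in $U/U_{j+1}$. The set $\cM_0$ is a point.

Let $\tilde\gamma\colon U\to U$ be a lift of $\alpha(\gamma)$. Then
$\tilde\gamma(x\lambda)=\tilde\gamma(x)\theta(\lambda)$ for an automorphism
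$\theta$ of $\Delta$. By Malcev's theorem, $\theta$ extends uniquely to an
automorphism of $U$. The formula
\[
\tilde\gamma\cdot f=\theta\circ f\circ\tilde\gamma^{-1}
\]
defines an action of the group of all such lifts on $\cF_j$ and on $\cM_j$. The
deck transformation $x\mapsto x\lambda$ sends $f$ to $\lambda^{-1}f$. Therefore
we obtain an action of $\Gamma$ on $\cM_j$, and the projections
$\cM_j\to\cM_{j-1}$ are equivariant. Put $Z_j=U_j/U_{j+1}$. Let $B=C(Y,\R)/\R$,
with the quotient norm and the isometric action induced by $\alpha$.

\begin{lem}\label{Lemfibre}
Each fibre of $\cM_j\to\cM_{j-1}$ is an affine space under $B\otimes Z_j$. The
stabilizer of a point of $\cM_{j-1}$ acts on the fibre by affine maps, with
linear part the tensor product representation on $B\otimes Z_j$.
\end{lem}

\begin{proof}
The projection $U/U_{j+1}\to U/U_j$ has a continuous section. Composing $q$ with
it, we see that every $\bar f\in\cF_{j-1}$ lifts to $\cF_j$. Every point of the
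fibre over the class of $\bar f$ is represented by such a lift. Two lifts differ
by a function $\phi\in C(Y,Z_j)$, and they define the same point of $\cM_j$ if
and only if $\phi$ is constant. Finally,
$\tilde\gamma\cdot(\phi f)=(\rho(\gamma)\circ\phi\circ\alpha(\gamma)^{-1})\,
(\tilde\gamma\cdot f)$.
\end{proof}

Every $f\in\cF_r$ descends to a map $h_f\colon Y\to Y$. Since $U$ is
contractible, $h_f$ is homotopic to the identity and hence onto. Conversely,
every map homotopic to the identity is of this form.

\begin{lem}\label{Lemfix}
The class of $f\in\cF_r$ is fixed by $\gamma$ if and only if
$h_f\circ\alpha(\gamma)=T\circ h_f$ for an affine map $T$ of $Y$.
\end{lem}

\begin{proof}
The class is fixed if and only if $f\circ\tilde\gamma=x_0\,(\theta\circ f)$ for
some $x_0\in U$. In this case put $T(x\Delta)=x_0\theta(x)\Delta$. Conversely, if
$T$ exists, then $f\circ\tilde\gamma=\tilde T\circ f$ for a suitable lift
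$\tilde T(x)=x_0\theta'(x)$ of $T$. Comparing the behavior of both sides under
$\Delta$ gives $\theta'=\theta$.
\end{proof}

We deduce Theorem \ref{Thrm1}. Each $Z_j$ is a direct summand of the linear
data, so \eqref{real} holds for $B\otimes Z_j$. This means that every affine
action with this linear part has exactly one fixed point. By Lemma
\ref{Lemfibre} and induction on $j$, the group $\Gamma$ has exactly one fixed
point in $\cM_r$. Lemma \ref{Lemfix} now gives the existence and uniqueness of
$h$, together with affine maps $\alpha_0(\gamma)$. They form an action, because
$h$ is onto.

Suppose that $\alpha(\gamma_0)$ is Anosov. By the theorem of Franks and Manning
\cite{Fr}, \cite{Ma}, $\rho(\gamma_0)$ has no eigenvalue of modulus one, and
$\alpha(\gamma_0)$ is conjugate to an affine map by a homeomorphism $h_0$
homotopic to the identity. The tensor product of an isometry and a hyperbolic
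matrix has no non-zero fixed vector. So by Lemma \ref{Lemfibre}, $\gamma_0$ has
at most one fixed point in $\cM_r$. By Lemma \ref{Lemfix}, $h$ and $h_0$ differ
by a left translation. Thus $h$ is a homeomorphism. \qed

To obtain Corollary \ref{Cor}, note that the affine actions with linear data
$\rho$, up to conjugation by translations, form the group $H^1(\Gamma,\T^d)$.
Since $\Gamma$ is finitely generated, this is a compact Lie group. Its Lie
algebra is $H^1(\Gamma,\R^d)=0$, so it is finite. By the long exact cohomology
sequence it is isomorphic to the kernel of
$H^2(\Gamma,\Z^d)\to H^2(\Gamma,\R^d)$. This kernel is finite and contains all
torsion elements, so it is the torsion subgroup. The second assertion is
Theorem \ref{Thrm1}. A class of order $k$ in $H^1(\Gamma,\T^d)$ is represented
by a cocycle with values in the finite group of $k$-torsion points. Such a
cocycle vanishes on a subgroup of finite index, which gives the last assertion.
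\qed

\section{Actions on homogeneous spaces}\label{sechom}

Let $L$, $\Delta$ and $\pi$ be as in Theorem \ref{Thrm2} and let $\lL$ be the Lie
algebra of $L$. Following Fisher and Margulis \cite{FM}, we regard a
perturbation of the action as a perturbation of a constant cocycle. We then use
the cohomological approach of Weil \cite{We} to local rigidity, in a Banach
space of continuous functions.

Fix a finite presentation of $\Gamma$ with generating set $S$ and set of
relators $Q$. For a real isometric Banach representation $B$ consider the complex
\[
B\otimes\lL\xrightarrow{\ d\ }(B\otimes\lL)^S\xrightarrow{\ d'\ }(B\otimes\lL)^Q,
\]
with maximum norms. Here $(db)_s=s\cdot b-b$, and $d'c$ is obtained by extending
$c$ to a cocycle of the free group on $S$ and evaluating on $Q$. By \eqref{real},
$d$ is injective and its image is the kernel of $d'$. We need estimates which do
not depend on $B$.

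\begin{lem}\label{Lemunif}
There is $C>0$ such that for every $B$ and every $c\in(B\otimes\lL)^S$ there
exists $b\in B\otimes\lL$ with $|c-db|\le C|d'c|$ and $|b|\le C|c|$.
\end{lem}

\begin{proof}
For a sequence $(B_i)$ of isometric representations let $B_\infty$ be the space
of bounded sequences modulo sequences tending to zero. This is again an
isometric Banach representation, so \eqref{real} applies to it.

If there were $b_i\in B_i\otimes\lL$ with $|b_i|=1$ and $|db_i|\to0$, we would
get a non-zero invariant vector in $B_\infty\otimes\lL$. Hence
$|b|\le C_1|db|$, with $C_1$ independent of $B$. Suppose next that there is no
$C_2$, independent of $B$, with $\dist(c,\operatorname{im}d)\le C_2|d'c|$. After
scaling and subtracting coboundaries we find $c_i\in(B_i\otimes\lL)^S$ with
$\dist(c_i,\operatorname{im}d)=1$, $|c_i|\le2$ and $|d'c_i|\to0$. They define a
cocycle with values in $B_\infty\otimes\lL$, which must be a coboundary. So
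$|c_i-db_i|\to0$ for suitable $b_i$, a contradiction. Since
$\operatorname{im}d=\ker d'$ and the norm of $d'$ is bounded independently of
$B$, the two estimates imply the lemma.
\end{proof}

It remains to prove Theorem \ref{Thrm2}. Put $Y=L/\Delta$ and let $B=C(Y,\R)$,
with the action induced by $\alpha$. Thus $\Gamma$ acts on
$B\otimes\lL=C(Y,\lL)$ by
$(\gamma\cdot b)(y)=\Ad(\pi(\gamma))\,b(\alpha(\gamma)^{-1}y)$. All implied
constants below are independent of $\alpha$. For $c\in C(Y,\lL)^S$ put
\[
\kappa_c(s,y)=\exp\bigl(c_s(\alpha(s)y)\bigr)\pi(s),\qquad s\in S,\ y\in Y,
\]
and extend $\kappa_c$ to the free group on $S$ by
$\kappa_c(xx',y)=\kappa_c(x,\alpha(x')y)\kappa_c(x',y)$. We call $c$ \emph{flat}
if $\kappa_c(x,y)=1$ for all $x\in Q$ and $y\in Y$. For small flat $c$, the
Campbell--Hausdorff formula gives $d'c=O(|c|^2)$.

Since $Y$ is compact, the maps $X\mapsto\exp(X)y$ are charts of uniform size.
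So for small $\varepsilon$ there is $c$ with $|c|=O(\varepsilon)$ and
$\alpha(s)y=\kappa_c(s,y)y$. For $x\in Q$, the element $\kappa_c(x,y)$ is close
to $1$ and fixes $y$. Hence it equals $1$, and $c$ is flat.

Given a small flat $c$, choose $b$ by Lemma \ref{Lemunif} and define $c'$ by
\[
\exp(c'_s)=\exp(b)\exp(c_s)\exp(-s\cdot b).
\]
Then $\kappa_{c'}(x,y)=\exp(b(\alpha(x)y))\,\kappa_c(x,y)\exp(-b(y))$ for all
words $x$, so $c'$ is flat. Moreover,
\[
b=O(|c|),\qquad c'=c-db+O(|c|^2)=O(|c|^2).
\]
If $\varepsilon_0$ is small enough, then $|c'|\le|c|/2$ and the step can be
repeated indefinitely. It produces $b_1,b_2,\dots$ with
$|b_i|=O(2^{-i}\varepsilon)$. The products $\exp(b_i)\cdots\exp(b_1)$ converge
uniformly to a continuous map $\Phi\colon Y\to L$ within $O(\varepsilon)$ of $1$,
and
\[
\Phi(\alpha(s)y)\,\kappa_c(s,y)=\pi(s)\,\Phi(y),\qquad s\in S,\ y\in Y.
\]
Put $h(y)=\Phi(y)y$. Then $h(\alpha(s)y)=\pi(s)h(y)$ for $s\in S$, and hence for
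all elements of $\Gamma$. Finally, $h$ is $O(\varepsilon)$-close to the identity.
It is therefore homotopic to the identity and onto. \qed

\end{document}
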